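\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\val}[2]{\llbracket #1\rrbracket_{#2}}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Algebraic Independence for Pisot Morphic Words\\ over Algebraic Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bu$ be a fixed point of an irreducible Pisot morphism. Kebis, Luca, Ouaknine, Scoones, and Worrell showed that for algebraic $\beta$ with $|\beta|>1$ the number $\val{\bu}{\beta}:=\sum_{n\ge0}u_n\beta^{-n}$ is transcendental unless it belongs to $\mathbb Q(\beta)$, provided that the alphabet is binary or the Pisot conjecture holds. We prove, unconditionally and for every alphabet, that all algebraic relations among the numbers $\val{\bu}{\beta}$, as $\beta$ ranges over all algebraic bases, follow from linear relations. If the morphism is unimodular then the values with $\val{\bu}{\beta}\notin\mathbb Q(\beta)$ are algebraically independent. For the $k$-bonacci words, the values for all $k\ge2$ and all $\beta$ form one algebraically independent family. We also treat arbitrary morphic words of exponential growth, when the bases or the expansion factors are pairwise multiplicatively independent.
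\end{abstract}

\section{Introduction}

Cobham~\cite{Cob} proposed in 1968 that the digits of an algebraic irrational number can never be produced by iterating a morphism of exponential growth. For expansions in an integer base this is now a theorem. It is due to Adamczewski, Bugeaud, and Luca~\cite{ABL} for uniform morphisms, and to Adamczewski, Cassaigne, and Le~Gonidec~\cite{ACG} in general.

The question extends to an \emph{algebraic base}, that is, an algebraic number $\beta\in\mathbb C$ with $|\beta|>1$. Here one expects $\val{\bu}{\beta}:=\sum_{n\ge0}u_n\beta^{-n}$ to be transcendental unless it belongs to $\mathbb Q(\beta)$. Adamczewski and Faverjon~\cite{AF17} established this dichotomy for uniform morphisms. Kebis, Luca, Ouaknine, Scoones, and Worrell~\cite{KLOSW} established it for irreducible Pisot morphisms on two letters and, assuming the Pisot conjecture, on any alphabet. They also showed that the $k$-bonacci words take only transcendental values. Their method of echoing words has been developed by Nguyen~\cite{Ng}, who obtains transcendence measures, and by Seo and Steiner~\cite{SS}, who treat $S$-adic words under a tiling hypothesis.

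These results concern one base at a time. A stronger goal is to describe the algebraic relations among the values of a word in all bases. For the Fibonacci word there are none, by Masser's theorem on Hecke--Mahler series~\cite{Mas}. For automatic words, Adamczewski and Faverjon~\cite{AF,AFadd,AF26} proved algebraic independence under multiplicative independence assumptions on the bases or on the lengths of the morphisms. Dependent bases, such as $2,-2,4,8$, present a different difficulty. At suitable points, the lifting theorem of Mahler's method~\cite{AF} (see also~\cite{Bre}) reduces relations between values to relations between functions, but one must still find the latter. Such relations exist: there is an aperiodic automatic word with $\val{\bu}{2}\val{\bu}{4}=2$.

In this paper we treat the words considered in~\cite{KLOSW}, with no assumption on the bases and no appeal to the Pisot conjecture. Let $\bu$ be a fixed point of an irreducible Pisot morphism and let $\beta_1,\ldots,\beta_m$ be distinct algebraic bases. Our main result, Theorem~\ref{thm:main}, shows that
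\begin{quote}\itshape
the numbers $\val{\bu}{\beta_1},\ldots,\val{\bu}{\beta_m}$ are algebraically independent if and only if they are linearly independent together with $1$ over $\mathbb Q(\beta_1,\ldots,\beta_m)$. If the morphism is unimodular, this holds if and only if $\val{\bu}{\beta_i}\notin\mathbb Q(\beta_i)$ for all $i$.
\end{quote}
The case $m=1$ is the dichotomy of~\cite{KLOSW} in unconditional form. The proof also covers many morphisms that are not Pisot, including all irreducible morphisms on a prime number of letters. For invertible morphisms there are no exceptional bases, and in Theorem~\ref{thm:kbon} we deduce that the values of all $k$-bonacci words in all algebraic bases are algebraically independent.

Along the way we prove a result on arbitrary morphic words $\bw_1,\ldots,\bw_m$ of exponential growth, Theorem~\ref{thm:types}. Suppose that for all $i\ne j$ either the bases $\beta_i,\beta_j$ or the expansion factors of $\bw_i,\bw_j$ are multiplicatively independent. Then the numbers $\val{\bw_i}{\beta_i}$ that lie outside $\mathbb Q(\beta_i)$ are algebraically independent. This is a morphic counterpart of the results of~\cite{AF,AFadd,AF26}.

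The proof has two parts. The functional part, in Section~\ref{sec:functions}, concerns the multivariate generating series of a morphic word, which go back to Cobham~\cite{Cob}. Reducing their algebraic independence to a linear question about extensions of semisimple modules is a familiar device in the Galois theory of linear equations; compare~\cite{BS}. The new step is to settle the linear question by a local analysis at one well-chosen torsion point. The arithmetic part, in Section~\ref{sec:numbers}, uses the Subspace Theorem. It is close in spirit to work of Corvaja and Zannier~\cite{CZ02,CZ05}, from whom we take the idea of multiplying one approximation by many $S$-units.

\section{Preliminaries}

\subsection{Morphic Sequences}

Let $\Sigma=\{0,\ldots,d-1\}$ and let $\varphi:\Sigma^+\to\Sigma^+$ be a morphism. The row vector $[w]\in\mathbb N^d$ counts the occurrences of each letter in the word $w$. The \emph{incidence matrix} $M$ has rows $[\varphi(a)]$, so that $[\varphi(w)]=[w]M$. Its spectral radius $\theta$ is the \emph{expansion factor}. By a \emph{fixed point} we mean an infinite word $\bu=\lim_n\varphi^n(u_0)$, where $\varphi(u_0)\in u_0\Sigma^+$, in which every letter occurs. If $\theta>1$ and $\pi:\Sigma\to\mathbb Z$ is any map, the word $\pi(\bu)$ is called \emph{$\theta$-morphic}. We use the notation $\val{w}{\beta}=\sum_jw_j\beta^{-j}$ for finite words as well.

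We call $\varphi$ \emph{irreducible} if $d\ge2$, some power of $M$ is positive, and the characteristic polynomial of $M$ is irreducible over $\mathbb Q$. We then write $\lambda_1=\theta,\lambda_2,\ldots,\lambda_d$ for the eigenvalues. Since $|\lambda_j|<\theta$ for $j\ge2$, every power of $\theta$ has degree $d$, and so every power of $\varphi$ is irreducible. The morphism is \emph{Pisot} if $|\lambda_j|<1$ for $j\ge2$, and \emph{unimodular} if $\det M=\pm1$.

We use the Pisot property only through the following consequence. Call an irreducible morphism \emph{non-resonant} if $\lambda_1^{\mu_1}\cdots\lambda_d^{\mu_d}=1$ with $\mu\in\mathbb Z^d$ implies $\mu_1=\cdots=\mu_d$. This property passes to powers of $\varphi$. Write $\one=(1,\ldots,1)$.

\begin{proposition}\label{prop:nonres}
An irreducible morphism is non-resonant if it is Pisot, if $d$ is prime, or if the Galois group acts doubly transitively on the eigenvalues.
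\end{proposition}
\begin{proof}
The Pisot case is due to Mignotte~\cite{Mig}. Given a relation $\mu$, let $\mu_j$ be its least entry. Then $\prod_l\lambda_l^{\mu_l-\mu_j}=(\det M)^{-\mu_j}$ is rational and a non-zero algebraic integer, so it has modulus at least one. An automorphism sending $\lambda_j$ to $\theta$ turns it into a product of eigenvalues of modulus less than one. Hence the product is empty.

In the other two cases $\one^\perp\subset\mathbb Q^d$ is a non-trivial irreducible representation of the Galois group (for prime $d$, already of a $d$-cycle). The relations span a subrepresentation of $\mathbb Q\one\oplus\one^\perp$. It does not contain $\one^\perp$, as $|\lambda_1|\ne|\lambda_2|$, so it lies in $\mathbb Q\one$.
\end{proof}

\subsection{Number Theory}

Let $K\subset\mathbb C$ be a number field. We normalise its absolute values so that the product formula holds and $H(\boldsymbol a)=\prod_v\max_j|a_j|_v$ is the absolute Weil height. Put $H(a):=H(1,a)$. For $a\neq0$ we have $H(a)^{-1}\le|a|_v\le H(a)$, and $qa$ is an algebraic integer for some positive integer $q\le H(a)^{[K:\mathbb Q]}$. The inclusion $K\subset\mathbb C$ defines a place $v_0$, with $|\cdot|_{v_0}=|\cdot|^\sigma$ for some $\sigma>0$.

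Let $S$ be a finite set of places containing the Archimedean ones, and let $\mathcal O_S$ be the ring of $S$-integers. We need the Subspace Theorem of Schmidt and Schlickewei, and the theorem on unit equations of Evertse and of van der Poorten and Schlickewei. Both can be found in~\cite[Chapter 7]{BG}.

\begin{theorem}\label{thm:subspace}
Let $m\ge2$ and $\varepsilon>0$. For each $v\in S$ let $L_{1,v},\ldots,L_{m,v}$ be linearly independent linear forms over $K$ in $m$ variables. Then the non-zero $\boldsymbol a\in\mathcal O_S^m$ with $\prod_{v\in S}\prod_j|L_{j,v}(\boldsymbol a)|_v\le H(\boldsymbol a)^{-\varepsilon}$ lie in finitely many proper subspaces of $K^m$.
\end{theorem}

\begin{theorem}\label{thm:unit}
For $c_1,\ldots,c_m\in K^\times$, the equation $c_1a_1+\cdots+c_ma_m=1$ has only finitely many solutions in $S$-units for which no non-empty subsum vanishes.
\end{theorem}

\subsection{Difference Modules}

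Let $F$ be a field with an endomorphism $\tau$ whose fixed field is $\mathbb C$. A \emph{module} is a finite-dimensional $F$-vector space $V$ with an additive map $\tau:V\to V$ that satisfies $\tau(gv)=\tau(g)\tau(v)$ and sends bases to bases. Submodules are $\tau$-stable subspaces, and homomorphisms are linear maps commuting with $\tau$. Quotients and tensor products of modules are modules. So is the dual $V^*$, by the rule $(\tau\phi)(\tau v)=\tau(\phi(v))$. A module is \emph{semisimple} if it is a sum of simple submodules.

\begin{proposition}\label{prop:semisimple}
If $V$ is semisimple, then so is every module obtained from $V$ by taking duals, tensor products, submodules, and quotients.
\end{proposition}
\begin{proof}
Suppose that $\tau$ is bijective on $F$. By~\cite[Section 1.4]{vdPS}, the tensor category generated by $V$ is equivalent to the category of representations of a linear algebraic group over $\mathbb C$, with $V$ corresponding to a faithful representation. A group with a faithful semisimple representation is reductive, so all its representations are semisimple.

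In general, extend scalars to $F_\infty=\bigcup_n\tau^{-n}(F)$, on which $\tau$ is bijective and has the same fixed field. This does not change the lattice of submodules of any module. Indeed, a high power of $\tau$ maps a basis of a submodule over $F_\infty$ to a basis of the same submodule that is defined over $F$.
\end{proof}

\section{Prefix Series}

We attach to a fixed point one power series for each letter, recording the letter counts of the prefixes that precede it. Two examples indicate how these series will be used.

\subsection{The Fibonacci Word}

For the fixed point $01001\cdots$ of $0\mapsto01$, $1\mapsto0$, the series are
\[ f_0=1+x_0x_1+x_0^2x_1+\cdots,\qquad f_1=x_0+x_0^3x_1+\cdots . \]
With $Tx=(x_0x_1,x_0)$ we have $f_1(x)=x_0f_0(Tx)$. Also $(1-x_0)f_0+(1-x_1)f_1=1$, since the sum telescopes. Eliminating $f_0$ leaves an inhomogeneous equation of order one for $f_1$. Equations of this shape underlie Masser's theorem.

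\subsection{The Tribonacci Word}

For $0\mapsto01$, $1\mapsto02$, $2\mapsto0$, the vector $f$ of three series satisfies
\[ f(x)=\begin{pmatrix}1&1&1\\x_0&0&0\\0&x_0&0\end{pmatrix}f(x_0x_1,x_0x_2,x_0),\qquad \sum_a(1-x_a)f_a(x)=1 . \]
Elimination now leaves a system of order two. To compare the bases $\beta$ and $\beta^2$ we must compare $f(x)$ with $f(x_0^2,x_1^2,x_2^2)$. At the point $(1,-1,1)$, all coefficients $1-x_a^2$ of the telescoping identity for the second vector vanish, while the coefficients for the first do not. We will show that a relation between the two vectors is incompatible with this difference.

\subsection{Definition of Prefix Series}

Let $x=(x_0,\ldots,x_{d-1})$ and write $x^p=\prod_ax_a^{p_a}$ for $p\in\mathbb Z^d$.

\begin{definition}
The \emph{prefix series} of a fixed point $\bu$ of $\varphi$ are
\[ f_a(x):=\sum_{j\,:\,u_j=a}x^{[u_0\cdots u_{j-1}]}\qquad(a\in\Sigma). \]
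\end{definition}

Let $f$ be the column vector of these series and $r(x)$ the row vector $(1-x_a)_a$. Define a monomial map $T$ and a polynomial matrix $A$ by
\[ (Tx)_a:=x^{[\varphi(a)]},\qquad A_{a,b}(x):=\sum_{\varphi(b)=waw'}x^{[w]} . \]
The factorisation $\bu=\varphi(u_0)\varphi(u_1)\cdots$ and telescoping give
\begin{equation}\label{eq:basic}
f(x)=A(x)f(Tx),\qquad r(x)f(x)=1,\qquad r(x)A(x)=r(Tx),\qquad A(\one)=M^\top .
\end{equation}
Similarly, the factorisation $\bu=\varphi^e(u_0)\varphi^e(u_1)\cdots$ gives, for every $e\ge0$,
\begin{equation}\label{eq:value}
\val{\pi(\bu)}{\beta}=\sum_aY_af_a(z),\qquad\text{where } Y_a=\val{\pi(\varphi^e(a))}{\beta},\quad z_a=\beta^{-|\varphi^e(a)|}.
\end{equation}

\section{Twisted Prefix Series Are Independent}\label{sec:functions}

Throughout this section $\varphi$ is non-resonant and $N$ is a positive integer with $M^2\equiv M\pmod N$. Given $N$, this congruence can be arranged by replacing $\varphi$ with a power. It implies that $T^2=T$ on the $N$-torsion points of the torus $(\mathbb C^\times)^d$.

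A \emph{twist} of \emph{degree} $k\geq1$ is a map
\[ y(x)=\bigl(\zeta^{|\varphi(a)|}x_a^k\bigr)_{a\in\Sigma},\qquad\text{where } k\mid N \text{ and }\zeta^{N/k}=1 . \]
Its vector of coefficients is $T(\zeta,\ldots,\zeta)$, which is fixed by $T$. Hence $y$ commutes with $T$. A \emph{centre} of $y$ is a point $\eta$ with $y(\eta)=\one$ and $T\eta=\eta$. Centres exist: any solution of $y(\eta')=\one$ is $N$-torsion, so $T\eta'$ is a centre. If $\varphi$ is unimodular then $M$ is the identity modulo $N$. In that case $y(x)=(\zeta x_a^k)_a$, and every solution of $y(\eta)=\one$ is a centre.

\begin{theorem}\label{thm:functions}
If $y_1,\ldots,y_m$ are distinct twists, then the $m(d-1)$ series $f_a(y_i(x))$, for $1\le i\le m$ and $a\ne0$, are algebraically independent over $\mathbb C(x)$.
\end{theorem}

The proof occupies the rest of the section. We write $k_i$ for the degree of $y_i$.

\subsection{Eigencurves}

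Put $F:=\mathbb C(x)$ and $\tau g:=g\circ T$. Choose eigenvectors $\bv_j$ with $M\bv_j=\lambda_j\bv_j$. If $\eta$ is a point of the torus fixed by $T$, the \emph{eigencurves} through $\eta$ are defined coordinatewise by
\[ \alpha_j(s):=\eta\exp(s\bv_j)\qquad(1\le j\le d). \]
They satisfy $T\alpha_j(s)=\alpha_j(\lambda_js)$.

\begin{lemma}\label{lem:curves}\leavevmode
\begin{enumerate}
\item No non-zero Laurent polynomial vanishes identically on an eigencurve.
\item The fixed field of $\tau$ in $F$ is $\mathbb C$.
\item Let $g_1,\ldots,g_l$ be Laurent polynomials with no common factor and let $c\in F$. If every $c\,\tau g_i$ is regular at $\eta$, then so is $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rational row vectors annihilating $\bv_j$ form a proper $M$-invariant subspace of $\mathbb Q^d$, which is zero by irreducibility. So distinct monomials restrict on $\alpha_j$ to non-zero multiples of distinct exponentials. This proves Item~1.

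If $\tau g=g$, the meromorphic function $g\circ\alpha_1$ is invariant under $s\mapsto\theta s$ and hence constant. By Item~1, $g$ is constant.

Finally, $T$ is a finite surjective map of the torus, so preimages of subvarieties of codimension at least two again have codimension at least two. Thus the $\tau g_i$ have no common factor, and Item~3 follows from unique factorisation.
\end{proof}

\subsection{The Module of a Twist}

Put $r_i:=r\circ y_i$ and $A_i:=A\circ y_i$. Let $X_i=(X_{i,a})_{a\in\Sigma}$ be columns of indeterminates and set
\[ \cP:=F[X_1,\ldots,X_m]/(r_1X_1-1,\ldots,r_mX_m-1). \]
This is a polynomial ring over $F$ in the $X_{i,a}$ with $a\ne0$. By~\eqref{eq:basic}, we can extend $\tau$ to $\cP$ by $\tau X_i:=A_i^{-1}X_i$. The evaluation map $X_i\mapsto f\circ y_i$, with values in the fraction field of $\mathbb C[[x]]$, is then well defined and commutes with $\tau$. We must show that it is injective.

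Let $\cF_i\subset\cP$ be the module with basis $(X_{i,a})_{a\in\Sigma}$. It contains $F$, since $1=r_iX_i$. Put $V_i:=\cF_i/F$. The module $\cF:=\sum_i\cF_i$ consists of the polynomials of degree at most one, and $\cF/F=\bigoplus_iV_i$.

\begin{lemma}\label{lem:simple}
Each $V_i$ is simple.
\end{lemma}
\begin{proof}
Identify $pX_i\in\cF_i$ with the row vector $p\in F^d$. Suppose that a submodule $\cN$ contains $r_i$ and has dimension $q$, where $2\le q\le d-1$. Let $\omega\in\bigwedge^qF^d$ span $\bigwedge^q\cN$, scaled so that its coordinates are Laurent polynomials with no common factor. Since $\cN$ is stable,
\begin{equation}\label{eq:plucker}
c(x)\,\omega(Tx)=\omega(x)\cdot\textstyle\bigwedge^qA_i(x)
\end{equation}
for some $c\in F$. Let $\eta$ be a centre of $y_i$. Then $A_i(\eta)=M^\top$, and $c$ is regular at $\eta$ by Lemma~\ref{lem:curves}.

On the $j$-th eigencurve through $\eta$, write $\omega(\alpha_j(s))=\omega_js^{n_j}+O(s^{n_j+1})$ with $\omega_j\ne0$. Comparing leading terms in~\eqref{eq:plucker} gives
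\[ c(\eta)\lambda_j^{n_j}\omega_j=\omega_j\cdot\textstyle\bigwedge^qM^\top . \]
The vector $\omega_j$ is decomposable, being a limit of decomposable vectors. It therefore represents a $q$-dimensional subspace invariant under $M^\top$. This subspace is spanned by the $\bv_l^\top$ for $l$ in some set $J_j$ of size $q$, and
\begin{equation}\label{eq:ceta}
c(\eta)=\lambda_j^{-n_j}\prod_{l\in J_j}\lambda_l .
\end{equation}
Moreover $r_i\wedge\omega=0$ and $r_i(\alpha_j(s))=-k_is\,\bv_j^\top+O(s^2)$. Hence $\bv_j^\top\wedge\omega_j=0$, that is, $j\in J_j$.

If $\omega(\eta)\ne0$, then all $\omega_j$ equal $\omega(\eta)$. The sets $J_j$ then coincide and contain every index, contradicting $q<d$. Thus $n_j\ge1$ for all $j$. Consequently the largest exponent of an eigenvalue in~\eqref{eq:ceta} is $1$, and it is attained exactly on the non-empty set $J_j\setminus\{j\}$. By non-resonance, the exponent vectors for different $j$ differ by multiples of $\one$. So $J_j\setminus\{j\}$ does not depend on $j$. But then this set omits every index, a contradiction.
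\end{proof}

\begin{lemma}\label{lem:centre}
Let $I$ be a non-empty set of indices such that the modules $V_i$, $i\in I$, are isomorphic. Then there are $i\in I$ and a centre $\eta$ of $y_i$ such that $y_j(\eta)\ne\one$ for all $j\in I\setminus\{i\}$.
\end{lemma}
\begin{proof}
Note first that distinct twists of the same degree agree at no point of the torus.

Suppose that $\varphi$ is unimodular. Take $i\in I$ with $k_i$ maximal, and a solution of $y_i(\eta)=\one$ for which $\eta_1/\eta_0$ is a primitive $k_i$-th root of unity. If $j\in I$ and $y_j(\eta)=\one$, then $k_i\mid k_j$. Hence $k_j=k_i$ and $j=i$.

Suppose now that $|\det M|>1$. It suffices to show that all $k_i$, $i\in I$, are equal. Put $\delta:=\det A$ and $\delta_i:=\delta\circ y_i$. There is a point $\kappa\ne\one$ of the torus with $T\kappa=\one$. By~\eqref{eq:basic} we have $r(\kappa)A(\kappa)=0$, so $\delta(\kappa)=0$. Since $\delta(\one)\neq0$, the Newton polytope $\Delta(\delta)$ has at least one edge.

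The module $\bigwedge^{d-1}V_i\cong\bigwedge^d\cF_i$ has a generator that $\tau$ multiplies by $\delta_i^{-1}$. For $i,j\in I$ we thus have $\delta_i/\delta_j=\tau(h)/h$, where $h=h_1/h_2$ is a quotient of non-zero polynomials. Iterating gives
\[ h_1\cdot\tau^nh_2\cdot\prod_{l=0}^{n-1}\tau^l\delta_i=h_2\cdot\tau^nh_1\cdot\prod_{l=0}^{n-1}\tau^l\delta_j . \]
Assume that $k_i>k_j$. Taking Newton polytopes and cancelling a common Minkowski summand, we obtain
\[ \Delta(h_1)+\Delta(h_2)M^n+(k_i-k_j)\sum_{l=0}^{n-1}\Delta(\delta)M^l=\Delta(h_2)+\Delta(h_1)M^n . \]
The edge directions of a Minkowski sum are exactly those of its summands. So the number of edge directions on the right is bounded independently of $n$. On the left there are at least $n$, because no power of $M$ has a rational eigenvector. This is a contradiction for large $n$.
\end{proof}

\begin{lemma}\label{lem:socle}
The only simple submodule of $\cF$ is $F$.
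\end{lemma}
\begin{proof}
Suppose that $\cN\ne F$ is a simple submodule. Then $\cN$ embeds in $\bigoplus_iV_i$. Let $I$ be the set of indices for which the projection $\cN\to V_i$ is non-zero. By Lemma~\ref{lem:simple} these projections are isomorphisms. Choose $i$ and $\eta$ as in Lemma~\ref{lem:centre}, and put $\cF':=F+\sum_{j\in I\setminus\{i\}}\cF_j$. Then $\cF'+\cF_i=\cF'\oplus\cN$. Projection along $\cN$ gives a homomorphism $\Theta:\cF_i\to\cF'$ with $\Theta(1)=1$.

For each $j\in I\setminus\{i\}$ choose a letter $a_j$ at which $r_j(\eta)$ has a non-zero entry. Let $X'$ be the column consisting of $1$ followed by the $X_{j,a}$ with $j\in I\setminus\{i\}$ and $a\ne a_j$. It is a basis of $\cF'$. In the equation $X_j=A_j\,\tau X_j$, eliminate $\tau X_{j,a_j}$ by means of $\tau(r_j)\,\tau X_j=1$. Since $T\eta=\eta$, this yields $X'=A'\,\tau X'$ with a matrix $A'$ that is regular at $\eta$.

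Write $\Theta(X_i)=g^{-1}PX'$, where $g$ and the entries of the matrix $P$ are Laurent polynomials with no common factor. Applying $\Theta$ to $X_i=A_i\,\tau X_i$ and comparing coordinates in the basis $\tau X'$ gives
\[ c\,\tau P=A_i^{-1}PA',\qquad\text{where } c:=g/\tau g . \]
The right-hand side is regular at $\eta$, because $A_i(\eta)=M^\top$ is invertible. So is $c\,\tau g=g$. Hence $c$ is regular at $\eta$ by Lemma~\ref{lem:curves}.

Let $n_l\ge0$ be the order of vanishing of $g\circ\alpha_l$ at $0$. From $g=c\,\tau g$ we get $c(\eta)\lambda_l^{n_l}=1$ for every $l$. Thus $\lambda_1^{n_1}\lambda_2^{-n_2}=1$, and non-resonance gives $n_1=-n_2$. It follows that $n_1=0$, that is, $g(\eta)\ne0$.

On the other hand, $\Theta(r_iX_i)=\Theta(1)=1$ says that $r_iP=(g,0,\ldots,0)$. Since $r_i(\eta)=0$, we obtain $g(\eta)=0$, a contradiction.
\end{proof}

\subsection{Algebraic Independence}

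\begin{proof}[Proof of Theorem~\ref{thm:functions}]
Suppose that the evaluation map has a non-zero kernel. Let $e\ge1$ be the least degree of a non-zero element of the kernel, and let $E$ be the module of kernel elements of degree at most $e$. Put $V:=\cF/F$, which is semisimple by Lemma~\ref{lem:simple}. Taking homogeneous parts of degree $e$ embeds $E$ in the symmetric power $\mathrm{Sym}^eV$.

Each $\phi\in V^*$, viewed as a linear form on $\cF$ that vanishes on $F$, extends uniquely to an $F$-linear derivation $D_\phi$ of $\cP$. The identity $\tau(D_\phi p)=D_{\tau\phi}(\tau p)$ holds on $\cF$, and hence on $\cP$ by the Leibniz rule. Therefore
\[ (V^*)^{\otimes(e-1)}\otimes E\to\cF,\qquad \phi_1\otimes\cdots\otimes\phi_{e-1}\otimes p\mapsto D_{\phi_1}\cdots D_{\phi_{e-1}}p \]
is a homomorphism. Its source is semisimple by Proposition~\ref{prop:semisimple}, so its image lies in $F$ by Lemma~\ref{lem:socle}. This is impossible, since a polynomial of degree $e$ has a non-constant partial derivative of order $e-1$.
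\end{proof}

\section{From Series to Numbers}\label{sec:numbers}

\subsection{Convergent Series}

We will let $e$ tend to infinity in~\eqref{eq:value}. To avoid repeatedly passing to subsequences, fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$ and the phrase \emph{almost all $n$} refer to this ultrafilter. Let $\Omega$ be the field of complex sequences modulo equality for almost all $n$. It contains $\mathbb C$ as the constant sequences.

Fix $K$, $S$, and a \emph{scale}, that is, a sequence of positive reals $L_n\to\infty$. The sequences $(y_n)$ in $K$ with $\log H(y_n)=O(L_n)$ form a subfield $\cK$ of $\Omega$. For $y\in\cK^\times$ put
\[ \ord y:=-\lim_n\frac{\log|y_n|}{L_n}\in\mathbb R . \]
Complex numbers that are algebraically independent over $K$ remain so over $\cK$, since a non-trivial relation over $\cK$ gives one over $K$ for almost all $n$.

A \emph{monomial group} is a group $\Gamma\cong\mathbb Z^D$, $D\ge1$, of sequences of $S$-units with $\log H(\gamma_n)=O(L_n)$, in which only the identity is constant in $\Omega$. Its elements are linearly independent over $K$ in $\cK$. Indeed, by Theorem~\ref{thm:unit}, the ratio of two terms of a minimal relation would lie in a finite set for almost all $n$, and hence be constant. Thus the group ring $R:=K[\Gamma]$ is a subring of $\cK$.

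\begin{definition}
A formal series $\sum_{\gamma\in\Gamma}c_\gamma\gamma$ with coefficients in $K$ is \emph{convergent} if for every $\rho>0$ there is a finite set $\Lambda\subset\Gamma$ such that
\[ \sum_{\gamma\notin\Lambda}|c_\gamma\gamma_n|\le\exp(-\rho L_n)\qquad\text{for almost all } n. \]
\end{definition}

The support of a convergent series has only finitely many elements of order below any given bound. Also $\sum|c_\gamma\gamma_n|\le\exp(CL_n)$ for some $C$ and almost all $n$. It follows that the convergent series form a ring $\widehat R\supseteq R$, and that taking the \emph{value} $(\sum c_\gamma\gamma_n)_n$ is a ring homomorphism $\widehat R\to\Omega$.

\begin{proposition}\label{prop:transfer}
If $g_1,\ldots,g_s\in\widehat R$ are linearly independent over $R$, then their values are linearly independent over $\cK$.
\end{proposition}
\begin{proof}
Suppose that the values satisfy a non-trivial relation with coefficients $Z_j\in\cK$. Choose a basis $Y_1,\ldots,Y_q$ of the span of the $Z_j$ over the fraction field of $R$, scaled so that the $Z_j$ have coordinates in $R$. The relation becomes $\sum_aY_ah_a=0$ in $\Omega$, where the series $h_a=\sum_\gamma c_{a,\gamma}\gamma\in\widehat R$ are not all zero. After multiplying by a common denominator, we may assume that all $Y_{a,n}$ are algebraic integers.

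Order $\Gamma$ by $\ord$, breaking ties lexicographically in $\mathbb Z^D$. This total order respects multiplication, and the union of the supports of the $h_a$ has a least element. After dividing by it and renumbering, we may assume that this element is $1$ and that $c_{1,1}\ne0$.

Let $\rho>0$, to be chosen below. The constants $C_1,C_2$ will not depend on $\rho$. By convergence there is a finite set $\Lambda\subset\Gamma$ with least element $1$ such that, for almost all $n$,
\[ G_n:=\sum_a\sum_{\mu\in\Lambda}c_{a,\mu}Y_{a,n}\mu_n\qquad\text{satisfies}\qquad|G_n|\le\exp((C_1-\rho)L_n). \]
Let $\Phi\subset\Gamma$ be a cube with at least two elements, so large that the product set $\Psi:=\Phi\Lambda\supseteq\Phi$ has at most $2|\Phi|$ elements. Consider the $S$-integer points
\[ \boldsymbol a_n:=(Y_{a,n}\gamma_n)_{1\le a\le q,\ \gamma\in\Psi}, \]
and write $X_{a,\gamma}$ for the coordinate forms. We use these forms at every place of $S$, except that at $v_0$ we replace $X_{1,\gamma}$, for each $\gamma\in\Phi$, by $\sum_a\sum_{\mu\in\Lambda}c_{a,\mu}X_{a,\gamma\mu}$. Modulo the unchanged coordinates, the new forms are triangular with diagonal entries $c_{1,1}$. So the forms at $v_0$ are independent.

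The new form indexed by $\gamma$ takes the value $\gamma_nG_n$ at $\boldsymbol a_n$. By the product formula the $S$-units cancel, and the double product in Theorem~\ref{thm:subspace} equals
\[ \Bigl(\prod_{v\in S}\prod_a|Y_{a,n}|_v\Bigr)^{|\Psi|}\,\Bigl|\frac{G_n}{Y_{1,n}}\Bigr|_{v_0}^{|\Phi|}\le\exp\bigl(|\Phi|(C_2-\sigma\rho)L_n\bigr). \]
Fix $\rho$ with $C_2-\sigma\rho\le-1$. Since $\log H(\boldsymbol a_n)=O(L_n)$, the product is at most $H(\boldsymbol a_n)^{-\varepsilon}$ for some $\varepsilon>0$ and almost all $n$. By Theorem~\ref{thm:subspace}, a single proper subspace contains almost all $\boldsymbol a_n$. Its equation is a non-trivial linear relation among $Y_1,\ldots,Y_q$ over $R$, contrary to their choice.
\end{proof}

\subsection{Morphic Numbers as Convergent Series}\label{sec:setup}

Let $\pi(\bu)$ be $\theta$-morphic. By Perron--Frobenius theory, the eigenvalues of $M$ of modulus $\theta$ are $\theta$ times roots of unity. After replacing $\varphi$ with a power, $\theta$ is the only such eigenvalue. There are then an integer $s\ge0$ and constants $\kappa_a\ge0$, not all zero, with
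\begin{equation}\label{eq:growth}
|\varphi^e(a)|=(\kappa_a+o(1))\,e^s\theta^e\qquad\text{as the integer } e\to\infty .
\end{equation}
Since every letter occurs in some $\varphi^j(u_0)$, we have $\kappa_{u_0}>0$.

Call a sequence of exponents $(e_n)$ \emph{adapted} to the scale if $|\varphi^{e_n}(u_0)|\asymp L_n$. Let the base $\beta\in K$ be an $S$-unit. Taking $e=e_n$ in~\eqref{eq:value} defines elements $Y_a,z_a\in\cK$. We have
\[ \ord z_a=\ell_a\log|\beta|,\qquad\text{where }\ell_a:=\lim_n|\varphi^{e_n}(a)|/L_n\geq0 . \]

Given finitely many such words, bases, and adapted sequences, consider the subgroup of $\cK^\times$ generated by all the $z_a$. An element with a constant power is itself constant. Hence the constants in this group form a direct factor, and a complement $\Gamma$ is a monomial group. Each $z_a$ is a constant times an element of $\Gamma$.

Collecting terms makes each $f_a(z)$ a convergent series. Indeed, fix $h$. The terms of $f_a(z_n)$ with index $j\ge|\varphi^h(u_0)|$ are distinct powers of $\beta^{-1}$ with exponents at least $|\varphi^{e_n+h}(u_0)|$. By~\eqref{eq:growth} this bound exceeds $c\,\theta^hL_n$ for large $n$, where $c>0$ does not depend on $h$. Thus~\eqref{eq:value} expresses the constant $\val{\pi(\bu)}{\beta}$ as a $\cK$-linear combination of values of convergent series.

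\section{Independence for Morphic Words}

In this section, for $1\le i\le m$, $\bw_i$ is a $\theta_i$-morphic word, $\beta_i$ is an algebraic base, and $\xi_i:=\val{\bw_i}{\beta_i}$. Indices $i,j$ belong to the same \emph{class} if $\theta_i,\theta_j$ are multiplicatively dependent. They have the same \emph{type} if, in addition, $\beta_i,\beta_j$ are multiplicatively dependent. We write $c(i)$ for the class of $i$, and add a subscript $i$ to the notation of Section~\ref{sec:setup}.

\begin{theorem}\label{thm:types}
Each $\xi_i$ is transcendental or belongs to $\mathbb Q(\beta_i)$. If, for each type, the $\xi_i$ of that type are algebraically independent, then $\xi_1,\ldots,\xi_m$ are algebraically independent.
\end{theorem}

We first choose a scale that separates the classes.

\begin{lemma}\label{lem:scale}
After replacing the morphisms with powers, there are a scale and adapted sequences such that the sum of the spaces
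$W_c:=\mathrm{span}_{\mathbb Q}\{\ell_{i,a}:c(i)=c\}\subset\mathbb R$
is direct.
\end{lemma}
\begin{proof}
We may assume that~\eqref{eq:growth} holds for every morphism, and that all morphisms in class $c$ have the same expansion factor $\vartheta_c$. Start with sequences $e_{i,n}\asymp n$ adapted to the scale $\exp(n)$, and let $W_c^0$ be the resulting spaces. Let $G$ be the closure of the group of vectors $(h_c\log\vartheta_c-t)_c$ with $h_c\in\mathbb Z$ and $t\in\mathbb R$.

Any $b\in G$ is the limit of vectors $(h_{c,n}\log\vartheta_c-t_n)_c$. By repeating terms we can ensure that $h_{c,n}$ and $t_n$ are $o(n)$. By~\eqref{eq:growth}, the sequences $e_{i,n}+h_{c(i),n}$ are adapted to the scale $\exp(n+t_n)$ and give $W_c=\exp(b_c)W_c^0$. It remains to choose $b$.

The identity component $G^0$ of $G$ is a real vector space of countable index in $G$. For $c\ne c'$, the image of $G$ in $(\mathbb R/\mathbb Z\log\vartheta_c)\times(\mathbb R/\mathbb Z\log\vartheta_{c'})$ is compact. It contains the image of the diagonal, which is dense by Kronecker's theorem, so it is the whole torus. Hence $b_c-b_{c'}$ takes uncountably many values on $G$ and does not vanish identically on $G^0$. We can therefore choose $b'\in G^0$ with distinct coordinates.

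For each of the countably many non-zero tuples $(w_c)\in\prod_cW_c^0$, the function $t\mapsto\sum_cw_c\exp(tb'_c)$ has finitely many real zeros. Take $b=tb'$ with $t$ avoiding all of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
For the first assertion, consider a single word and suppose that $\xi$ is algebraic. Put $K_0:=\mathbb Q(\beta)$ and $K:=K_0(\xi)$. The sequences in $\Gamma$ take values in $K_0$, and the series $f_a(z)$ have coefficients in $K_0$. Among $1$ and these series, choose a maximal family $1,g_1,\ldots,g_s$ that is linearly independent over $K_0[\Gamma]$. Expanding in a basis of $K$ over $K_0$ shows that it is also independent over $R$. By~\eqref{eq:value} we have $\xi=Z_0+\sum_jZ_jg_j$, where the $Z_j\in\cK$ are sequences in $K_0$. Since $\xi\in\cK$, Proposition~\ref{prop:transfer} gives $\xi=Z_0$. Hence $\xi\in K_0$.

For the second assertion we use induction on the number of types. Let $K$ contain all the bases, take the scale of Lemma~\ref{lem:scale}, and let $B$ be the multiplicative group generated by the bases. Fix a class $c_0$. The points $(\log|\beta_i|)^{-1}\otimes\beta_i$ with $c(i)=c_0$ lie on the affine hyperplane $\log|\cdot|=1$ of $\mathbb R\otimes_{\mathbb Z}B$. Two of them coincide exactly when the indices have the same type. Let $I$ be the type corresponding to a vertex of their convex hull. There is then a homomorphism $\psi_{c_0}:B\to\mathbb R$ that vanishes at $\beta_i$ for $i\in I$ and is positive at the other bases of class $c_0$. For $c\ne c_0$ put $\psi_c:=\log|\cdot|$.

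We claim that
\[ \nu(z_{i,a}):=\ell_{i,a}\,\psi_{c(i)}(\beta_i) \]
defines a real-valued homomorphism on the group generated by the $z_{i,a}$, vanishing on constants. Suppose that $\prod z_{i,a}^{p_{i,a}}$ is constant. Applying a homomorphism $\psi:B\to\mathbb Q$, dividing by $L_n$, and taking the limit gives $\sum p_{i,a}\ell_{i,a}\psi(\beta_i)=0$. By Lemma~\ref{lem:scale}, the sum over each class vanishes separately. Each $\psi_c$ is a real linear combination of such $\psi$, so the claim follows.

By construction, $\nu(z_{i,a})=0$ for $i\in I$. Also there is $\epsilon>0$ with $\nu(z_{i,a})\ge\epsilon\ord z_{i,a}$ for all $i\notin I$. Let $\mathcal A\subset\widehat R$ be the $K$-algebra generated by the series $f_{i,a}(z_i)$ with $i\in I$, and let $\mathcal B$ be the $R$-algebra generated by those with $i\notin I$. On the support of an element of $\mathcal A$ we have $\nu=0$. On the support of an element of $\mathcal B$ the function $\nu-\epsilon\ord$ is bounded below, so only finitely many terms have any given value of $\nu$.

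Let $(g_j)$ and $(h_l)$ be maximal $R$-linearly independent families in $\mathcal A$ and $\mathcal B$. Suppose that $\sum_jg_jb_j=0$ with $b_j\in\mathcal B$. Keeping only the terms with a given value of $\nu$ yields a relation among the $g_j$ over $R$. Hence all $b_j$ vanish. It follows that the products $g_jh_l$ are independent over $R$, and so their values are independent over $\cK$ by Proposition~\ref{prop:transfer}.

Thus the $\cK$-algebras spanned by the values of $\mathcal A$ and of $\mathcal B$ are linearly disjoint over $\cK$. The first contains the $\xi_i$ with $i\in I$, and the second contains the others. By hypothesis and by induction, each of these two families is algebraically independent over $K$, and hence over $\cK$. By linear disjointness, so is their union.
\end{proof}

\section{Independence for Pisot Morphic Words}

\subsection{The Main Result}

\begin{theorem}\label{thm:main}
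Let $\bu$ be a fixed point of an irreducible Pisot morphism $\varphi$ or, more generally, of a non-resonant morphism. Let $\beta_1,\ldots,\beta_m$ be distinct algebraic bases, and suppose that the numbers $\xi_i:=\val{\bu}{\beta_i}$ are algebraically dependent.
\begin{enumerate}
\item There is a set of indices $J$ such that $\beta_i/\beta_j$ is a root of unity for all $i,j\in J$, and such that $1$ and the $\xi_i$, $i\in J$, are linearly dependent over $\mathbb Q(\beta_1,\ldots,\beta_m)$.
\item If $\varphi$ is unimodular, there are $i$ and $n$ such that $\xi_i=\val{\varphi^n(a)\varphi^n(a)\cdots}{\beta_i}$ for every letter $a$. In particular, $\xi_i\in\mathbb Q(\beta_i)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:nonres}, $\varphi$ is non-resonant. By Theorem~\ref{thm:types} we may pass to a subfamily and assume that the bases are pairwise multiplicatively dependent. They then generate a group of rank one in $K:=\mathbb Q(\beta_1,\ldots,\beta_m)$. So we can write $\beta_i=\zeta_i^{-1}\beta^{k_i}$, where $\beta\in K$ is an algebraic base, $\zeta_i\in K$ is a root of unity, and $k_i\ge1$.

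Choose $N$ with $k_i\mid N$ and $\zeta_i^{N/k_i}=1$ for all $i$, and replace $\varphi$ with a power such that $M^2\equiv M\pmod N$. Let $y_i$ be the twist defined by $\zeta_i$ and $k_i$. Take the scale $L_n=\theta^n$, choose $S$ so that $\beta$ is an $S$-unit, and put
\[ z_{a,n}:=\beta^{-|\varphi^n(a)|},\qquad Y_{i,a,n}:=\val{\varphi^n(a)}{\beta_i}. \]
For $n\geq1$ we have $|\varphi^n(a)|\equiv|\varphi(a)|\pmod N$, and so $\beta_i^{-|\varphi^n(a)|}$ is the $a$-th coordinate of $y_i(z_n)$. Writing $Y_i$ for the row vector $(Y_{i,a})_a\in\cK^d$, we obtain from~\eqref{eq:basic} and~\eqref{eq:value} that
\begin{equation}\label{eq:final}
\xi_i=Y_i\,f(y_i(z)),\qquad 1=r(y_i(z))\,f(y_i(z)).
\end{equation}

The $z_a$ freely generate a monomial group. Indeed, if $z^p$ is constant, then so is $\sum_ap_a|\varphi^n(a)|$. Dividing by $\theta^n$ and taking the limit gives $p\bv_1=0$, whence $p=0$ by irreducibility. The series $f_a(y_i(z))$ are convergent by the estimate in Section~\ref{sec:setup}. Now let $y$ range over the distinct twists among $y_1,\ldots,y_m$. By Theorem~\ref{thm:functions}, the series $f_a(y(z))$ with $a\ne0$ are algebraically independent over $R$. Applying Proposition~\ref{prop:transfer} to monomials in these series, we see that their values are algebraically independent over $\cK$.

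Put $J_y:=\{i:y_i=y\}$. Suppose that, for every $y$, the vector $r(y(z))$ and the vectors $Y_i$, $i\in J_y$, are linearly independent over $\cK$. Eliminating $f_0$ in~\eqref{eq:final} then expresses the $\xi_i$ as affine functions of algebraically independent elements, with linearly independent linear parts. So the $\xi_i$ are algebraically independent, contrary to assumption.

Hence there are $y$ and $n\geq 1$ such that $r(y(z_n))$ and the vectors $Y_{i,n}$, $i\in J_y$, are linearly dependent over $K$. Multiplying this dependence by $f(y(z_n))$ gives a linear dependence of $1$ and the $\xi_i$, $i\in J_y$. All indices in $J_y$ have the same $k_i$, so Item~1 holds with $J=J_y$.

If $\varphi$ is unimodular, then $y_i$ determines both $\zeta_i$ and $k_i$, so $J_y$ consists of a single index $i$. Thus $Y_{i,n}=t\,r(y(z_n))$ for some $t\in K$, and $t=\xi_i$ by~\eqref{eq:final}. In other words,
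\[ \xi_i=\frac{\val{\varphi^n(a)}{\beta_i}}{1-\beta_i^{-|\varphi^n(a)|}}\qquad\text{for all } a\in\Sigma, \]
which is Item~2.
\end{proof}

By Item~1, a maximal subfamily of the $\xi_i$ that is linearly independent together with $1$ is algebraically independent. So the ideal of algebraic relations among the $\xi_i$ is generated by polynomials of degree one.

\subsection{The Exceptions Are Necessary}

Linear relations between different bases do occur. The morphism $0\mapsto0001$, $1\mapsto01$ is irreducible Pisot with determinant $2$. In its fixed point the letter $1$ appears only at odd positions, so $\val{\bu}{-\beta}=-\val{\bu}{\beta}$.

Values in $\mathbb Q(\beta)$ occur even in the unimodular case. The morphism $0\mapsto01100$, $1\mapsto100$ is irreducible Pisot with determinant $-1$. If $\beta$ is the real root of $\beta^3=\beta+1$, then $\val{\varphi(a)}{\beta}=\beta^2(1-\beta^{-|\varphi(a)|})$ for both letters. By~\eqref{eq:basic} and~\eqref{eq:value}, $\val{\bu}{\beta}=\beta^2$.

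Finally, Item~1 fails for general morphic words. The fixed point $1100\cdots$ of $1\mapsto1100$, $0\mapsto0000$ has generating series $\prod_{n\ge0}(1+t^{4^n})$, so $\val{\bu}{2}\val{\bu}{4}=2$. The number $\xi=\val{\bu}{2}$ is irrational, and hence transcendental by Theorem~\ref{thm:types}. Thus $1,\xi,2/\xi$ satisfy no linear relation with algebraic coefficients.

\section{The $k$-Bonacci Numbers Are Independent}

For $k\ge2$, the $k$-bonacci word $\bu^{(k)}$ is the fixed point of the morphism on $\{0,\ldots,k-1\}$ given by $a\mapsto0(a+1)$ for $a<k-1$ and $k-1\mapsto0$.

\begin{theorem}\label{thm:kbon}
The numbers $\val{\bu^{(k)}}{\beta}$, for all $k\ge2$ and all algebraic bases $\beta$, are algebraically independent.
\end{theorem}

We deduce this from a more general statement. A morphism is \emph{invertible} if it extends to an automorphism of the free group on $\Sigma$. Such a morphism is unimodular.

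\begin{proposition}\label{prop:invertible}
If $\bu$ is a fixed point of an invertible non-resonant morphism $\varphi$, then the numbers $\val{\bu}{\beta}$, for all algebraic bases $\beta$, are algebraically independent.
\end{proposition}
\begin{proof}
Otherwise Theorem~\ref{thm:main} provides $\beta$, $n$, and $\xi$ with $\xi=\val{\varphi^n(a)\varphi^n(a)\cdots}{\beta}$ for all $a$. Let the free group act on $\mathbb C$, with the letter $a$ acting by $t\mapsto a+t/\beta$. A word $w$ acts by $t\mapsto\val{w}{\beta}+\beta^{-|w|}t$, so every $\varphi^n(a)$ fixes $\xi$. These words generate the free group. But the letters $0$ and $1$ have no common fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kbon}]
The $k$-bonacci morphism $\varphi$ is primitive. Its characteristic polynomial $t^k-t^{k-1}-\cdots-1$ is the minimal polynomial of a Pisot number $\theta_k$~\cite{Bra}. It is invertible, since $0=\varphi(k-1)$ and $a+1=\varphi(k-1)^{-1}\varphi(a)$. So Proposition~\ref{prop:invertible} gives the result for each fixed $k$. Every power of $\theta_k$ has degree $k$, and hence the $\theta_k$ are pairwise multiplicatively independent. Theorem~\ref{thm:types} completes the proof.
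\end{proof}

\section{Conclusion}

For a fixed point of an irreducible Pisot morphism, algebraic independence of the values reduces to linear independence, whatever the bases and whatever the spectrum of the associated shift. We leave three questions unanswered. First, we do not know whether Theorem~\ref{thm:main} holds for every irreducible morphism; our proof of Lemma~\ref{lem:simple} needs non-resonance. Second, we have not determined the relations between values of different words of the same type. Third, our method does not reach morphisms of polynomial growth, for which the convergence estimate of Section~\ref{sec:setup} fails. That case includes the transcendence of $\sum_n2^{-n^3}$.

\end{document}
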